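\documentclass{amsart}
\usepackage{amssymb,amsmath}
\DeclareMathOperator{\divergence}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\def\R{\mathbb{R}}
\def\epsilon{\varepsilon}
\def\phi{\varphi}
\def\ol#1{\overline{#1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Translating graphs without convexity]{Existence and Stability of Translating Graphs without Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the non-convex domains in $\R^3$ that carry a complete translating graph: they are the sides of the non-flat, properly embedded minimal surfaces of bounded curvature. In particular, mean convex translators in $\R^4$ need not be convex. We also prove that every entire translating graph, and every complete convex one of dimension at least two, is stable under perturbations that vanish at infinity. For complete translating graphs of bounded curvature, stability is equivalent to the divergence of one integral.
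\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a domain, that is, a connected open set. The graphs of functions $u(\cdot,t):\Omega\to\R$ move by mean curvature if
\begin{equation}\label{mcf}\tag{MCF}
\dot u=Qu:=\sqrt{1+|Du|^2}\,\divergence\left(\frac{Du}{\sqrt{1+|Du|^2}}\right).
\end{equation}
We call $U\in C^\infty(\Omega)$ a \emph{translating graph} with speed $c\ge0$ if $QU=c$, so that $U+ct$ solves \eqref{mcf}. We write $M$ for its graph, $A$ for the second fundamental form and $W=\sqrt{1+|DU|^2}$. We call $U$ \emph{complete} if the induced metric on $M$ is complete. The mean curvature is $c/W$, so $M$ is mean convex.

For $n=2$, all complete translating graphs are convex \cite{SX}. Our first theorem describes what replaces this for $n=3$. For a minimal surface $\Sigma\subset\R^3$, let $\kappa(\Sigma)$ be the supremum of its principal curvatures and $\lambda(\Sigma)$ the top of the spectrum of $\Delta_\Sigma+|A_\Sigma|^2$.

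\begin{theorem}\label{domain thm}
A non-convex domain $\Omega\subset\R^3$ carries a complete translating graph with positive speed if and only if it is one of the two components of $\R^3\setminus\Sigma$, where $\Sigma$ is a connected, non-flat, properly embedded minimal surface of bounded curvature.

For such a domain, the positive speeds that occur form a closed half-line $[c_*,\infty)$. With a universal constant $\epsilon_0>0$,
$$\max\left\{2\sqrt{\lambda(\Sigma)},\ \epsilon_0\,\kappa(\Sigma)\right\}\le c_*\le3\,\kappa(\Sigma).$$
Each of these translating graphs tends to $+\infty$ at $\Sigma$.
\end{theorem}

So either side of the catenoid, the helicoid, Costa's surface or the gyroid yields a complete embedded translator in $\R^4$ which has positive mean curvature and is not convex. Products with $\R^{n-3}$ give such examples for all $n\ge3$.

Our second theorem concerns the stability of arbitrary translating graphs. A function $f$ on $\Omega$ \emph{vanishes at infinity} if $\{|f|\ge\epsilon\}$ is a compact subset of $\Omega$ for every $\epsilon>0$. We set
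$$d\mu=\frac{e^{cU}}{W}\,dx$$
and call $\mu(\Omega)$ the \emph{mass} of $U$. By a \emph{solution} we mean a function $u\in C^\infty(\Omega\times(0,\infty))\cap C^0(\Omega\times[0,\infty))$ which fulfills \eqref{mcf} for $t>0$ and for which $u-U$ is bounded on bounded time intervals.

\begin{theorem}\label{stab thm}
Let $U$ be a translating graph with speed $c\ge0$ over $\Omega\subset\R^n$. Let $u_0\in C^0(\Omega)$ be such that $u_0-U$ vanishes at infinity.
\begin{enumerate}
\item[(i)] If the mass is infinite, there is a solution $u$ with $u(\cdot,0)=u_0$ such that
$$u(\cdot,t)-U-ct\to0\quad\text{as }t\to\infty,$$
smoothly on compact subsets of $\Omega$.
\item[(ii)] If, in addition, $U$ is complete and $|A|$ is bounded, the convergence is uniform on $\Omega$ and holds for every solution with initial data $u_0$.
\item[(iii)] If $U$ is complete, $|A|$ is bounded and the mass is finite, stability fails: there are arbitrarily small $u_0-U\in C^\infty_c(\Omega)$ for which every solution has $\liminf_{t\to\infty}(u-U-ct)>0$ at each point.
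\end{enumerate}
\end{theorem}

\begin{theorem}\label{mass thm}
A translating graph $U$ with speed $c>0$ has infinite mass if
\begin{enumerate}
\item[(a)] $\Omega=\R^n$, or
\item[(b)] $U$ is complete and convex and $n\ge2$, or
\item[(c)] $U$ is as in Theorem \ref{domain thm} and $c>4\,\kappa(\Sigma)$.
\end{enumerate}
\end{theorem}

Hence every entire translating graph with positive speed is stable, in every dimension. The perturbation may be large and may decay arbitrarily slowly. The curvature bound in (ii) is automatic if $U$ is convex, as then $|A|\le c$. It is also automatic for complete graphs with $n\le5$, see Lemma \ref{curv}.

We do not classify the translating graphs over a given domain, and Theorem \ref{domain thm} says nothing about convex domains. The grim reaper curve has finite mass; we do not know whether this can happen for a complete graph with $n\ge2$.

The proofs rest on the following ideas. To construct translating graphs, we solve Dirichlet problems below a supersolution that blows up at $\Sigma$, and translate the solutions vertically. A limit can degenerate only along a second complete minimal surface in $\ol\Omega$, and the strong half-space theorem forbids such a surface. The result is a front that invades the unstable stationary solution $\Sigma\times\R$. The half-line of speeds and the bound $2\sqrt\lambda$ are the analogues of those for the Fisher--KPP equation \cite{KPP}.

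For stability, we have no asymptotic expansion of $U$ from which to build barriers. We use instead that the vertical translates of $M$ foliate $\Omega\times\R$. This gives a relative energy and an $L^2(\mu)$-bound for the perturbation, and hence local convergence. For uniform convergence, we correct solutions of the linearized equation by two quadratic terms. The resulting barriers are valid for all times, and they lower any positive supremum of the perturbation by a definite amount.

Clutterbuck, Schn\"urer and Schulze \cite{CSS} proved stability without decay rates for the rotationally symmetric translator of Altschuler and Wu \cite{AW}, and for hyperplanes. Park \cite{Park} treats several further families of convex translators. Convex translators without rotational symmetry go back to Wang \cite{Wang}. The convexity theorem of Spruck and Xiao \cite{SX} led to the classification of complete translating graphs in $\R^3$ \cite{HIMW}. In higher dimensions, convexity has been proved under symmetry \cite{BLT} or two-convexity \cite{SS} assumptions. D\'avila, del Pino and Wei \cite{DPW} found non-convex entire examples for $n\ge8$, and Theorem \ref{stab thm}(i) applies to them. We know of no earlier non-convex complete translating graph with $3\le n\le7$. Mramor and Payne \cite{MP} constructed mean convex ancient flows out of certain asymptotically flat minimal hypersurfaces. Our graphs may be viewed as elliptic regularizations \cite{Ilm} of flows of this kind.

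Several tools are adapted from elsewhere. Exhaustion by Dirichlet problems is used in \cite{JS,Wang,HIMW}, and Shahriyari \cite{Sha} studied $\partial\Omega$ for $n=2$ by means of curvature estimates. Combining a relative energy with a weighted bulk term follows \cite{FHLS}; see also \cite{MiR}. Lemma \ref{linear} uses a form of the zero-two law \cite{OS}.

Section \ref{domain sec} contains the proof of Theorem \ref{domain thm}. We construct solutions and prove local convergence in Section \ref{exist sec}, and uniform convergence in Section \ref{conv sec}. Theorem \ref{mass thm} is proved in Section \ref{mass sec}. Appendices \ref{min app} and \ref{pde app} state results that we quote. Appendix \ref{graph app} gives an application to entire minimal graphs.

\section{Translating Solutions over Non-convex Domains}\label{domain sec}

Throughout, $z$ is the last coordinate of $\R^{n+1}$, $D$ denotes Euclidean derivatives, and $\nabla$, $\Delta$ refer to $M$. Invariance under vertical translations gives the Jacobi equation
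\begin{equation}\label{jacobi}
\Delta W^{-1}+c\left\langle\nabla U,\nabla W^{-1}\right\rangle+|A|^2W^{-1}=0.
\end{equation}
Where $|A|$ is bounded, $M$ is a graph over its tangent planes on discs of uniform size. Elliptic estimates and the Harnack inequality for \eqref{jacobi} then give interior bounds for all derivatives of $A$ and for $\nabla^j\log W$, $j\ge1$.

\begin{lemma}\label{curv}
Let $2\le n\le5$. If the closed intrinsic ball of radius $r$ about a point $X$ of a translating graph with speed $c$ is compact, then $|A|(X)\le C(c+1/r)$, where $C=C(n)$.
\end{lemma}
\begin{proof}
Take a sequence of counterexamples with $C\to\infty$. In each ball, rescale by $|A|$ at a point that maximizes the product of $|A|$ and the distance to the boundary. The rescaled speeds tend to zero. A subsequence converges to a complete, two-sided, non-flat minimal immersion. The functions $W^{-1}$, normalized at the base points, subconverge to a positive Jacobi field. So the limit is stable, contrary to Theorem \ref{bernstein}.
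\end{proof}

For the rest of this section, $n=3$.

\begin{lemma}\label{compact}
Let $U_k:\Omega_k\to\R$ be translating graphs with speeds $c_k\to c>0$, and let $\Omega_k\ni x_k\to x$. Assume that the closed intrinsic balls of radii $r_k\to\infty$ about $(x_k,U_k(x_k))$ are compact. Then a subsequence of the graphs of $U_k-U_k(x_k)$ converges smoothly, as pointed immersions. The image of the limit is either
\begin{enumerate}
\item a complete translating graph with speed $c$ over a domain $\Omega'\ni x$, each point of which lies in $\Omega_k$ for large $k$, or
\item a cylinder $\Sigma'\times\R$, where $\Sigma'\ni x$ is a connected, properly embedded minimal surface with $\kappa(\Sigma')\le Cc$.
\end{enumerate}
\end{lemma}
\begin{proof}
Lemma \ref{curv} gives a complete connected limit with $|A|\le Cc$. By \eqref{jacobi}, the vertical component of its normal is positive everywhere or vanishes identically.

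In the first case, the projection to $\R^3$ is a local diffeomorphism and a smooth limit of injective maps. Hence it is injective, and (1) follows.

In the second case, the limit is the product of $\R$ with a complete immersed minimal surface. It has no transversal self-intersections, since graphs are embedded. Two minimal discs that meet either coincide locally or cross transversally somewhere. So the image is a complete, injectively immersed minimal surface of bounded curvature. It is proper by Theorem \ref{min facts}(1).
\end{proof}

\subsection{The boundary of the domain}

\begin{lemma}\label{boundary}
Let $U:\Omega\to\R$ be a complete translating graph with speed $c>0$. Then $\partial\Omega$ is a union of connected, properly embedded minimal surfaces with $\kappa\le Cc$. If $\Omega$ is not convex, then $\partial\Omega$ is a single non-flat such surface $\Sigma$, and $\Omega$ is a component of $\R^3\setminus\Sigma$.
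\end{lemma}
\begin{proof}
Let $\Omega\ni x_k\to x\in\partial\Omega$ and apply Lemma \ref{compact} with $U_k=U$. Since $x\notin\Omega$, we are in case (2). Each point of $\Sigma'$ is a limit of points $y_k\in\Omega$ with $W(y_k)\to\infty$. Thus $\Sigma'\subset\partial\Omega$, which proves the first claim.

Each of these surfaces separates $\R^3$, and $\Omega$ lies on one side of it. If all are planes, $\Omega$ has a supporting plane at each boundary point and is convex. If one of them, $\Sigma$, is not flat, Corollary \ref{frankel} shows that $\partial\Omega=\Sigma$.
\end{proof}

\begin{lemma}\label{sign}
If $\Omega$ is not convex in Lemma \ref{boundary}, then $U\to+\infty$ at every point of $\Sigma$, and $c^2\ge4\lambda(\Sigma)$.
\end{lemma}
\begin{proof}
By Theorem \ref{bernstein}, $\lambda(\Sigma)>0$. Let $G\Subset\Sigma$ be a smooth domain, so large that its first Dirichlet eigenfunction $\chi>0$ satisfies $\Delta_\Sigma\chi+|A_\Sigma|^2\chi=\lambda\chi$ with $\lambda>0$.

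Use normal coordinates $(\sigma,d)\in\ol G\times(0,d_0]$ in $\Omega$, where $d=\dist(\cdot,\Sigma)$. The previous proof shows that $W\to\infty$ and $|\partial_dU|/W\to1$ as $d\to0$, uniformly in $\sigma$. So $\partial_dU$ has a fixed sign if $d_0$ is small. By completeness, the graph over each normal segment has infinite length. Hence $U\to+\infty$ or $U\to-\infty$ as $d\to0$, uniformly in $\sigma$ by monotonicity. We may therefore use $(\sigma,z)$ as coordinates on this part of $M$, for $z$ near $+\infty$ or near $-\infty$, respectively. Its vertical translates converge smoothly to $\ol G\times\R$. The function
$$Y(z)=\int_G\chi(\sigma)\,W^{-1}(\sigma,z)\,d\sigma$$
is positive and tends to zero as $|z|\to\infty$.

Let $|z_k|\to\infty$. A subsequence of $W^{-1}(\sigma,z_k+z)/Y(z_k)$ converges smoothly on $\ol G\times\R$ to a positive solution of
$$\phi_{zz}+c\phi_z+\Delta_\Sigma\phi+|A_\Sigma|^2\phi=0.$$
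Set $y(z)=\int_G\chi\phi$. The outer normal derivative of $\chi$ is non-positive, so Green's formula gives $y''+cy'+\lambda y\le0$. Thus $r=y'/y$ satisfies
$$r'\le-\left(r^2+cr+\lambda\right)\quad\text{on }\R.$$
If the bracket were positive somewhere, $r$ would blow up at a finite value of $z$, forwards or backwards. Therefore $r^2+cr+\lambda\le0$. This implies $c^2\ge4\lambda$ and $r\le-\lambda/c$.

As the sequence was arbitrary, $Y'<0$ for large $|z|$. A positive decreasing function cannot tend to zero as $z\to-\infty$, so $U\to+\infty$. Finally, we let $G$ exhaust $\Sigma$.
\end{proof}

\subsection{Existence of non-convex translating solutions}

We now fix $\Sigma$ as in Theorem \ref{domain thm}, a component $\Omega$ of its complement, and $x_0\in\Omega$.

\begin{lemma}\label{no loss}
Assume in Lemma \ref{compact} that $\Omega_k\subset\Omega$ and $x_k=x_0$. Then the limit is a complete translating graph over all of $\Omega$.
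\end{lemma}
\begin{proof}
In case (2) we would have $x_0\in\Sigma'\subset\ol\Omega$, contrary to Corollary \ref{frankel}. So we are in case (1), with $\Omega'\subset\Omega$. Lemma \ref{boundary} and Corollary \ref{frankel} give $\partial\Omega'\subset\Sigma$. As $\Omega$ is connected, $\Omega'=\Omega$.
\end{proof}

\begin{lemma}\label{super gives sol}
Let $c>0$. Suppose that $V\in C^\infty(\Omega)$ satisfies $QV\le c$ and tends to $+\infty$ at every point of $\Sigma$. Then $\Omega$ carries a complete translating graph with speed $c$.
\end{lemma}
\begin{proof}
We first exhaust $\Omega$ by smooth, strictly mean convex domains $\Omega_k\Subset\Omega$. On $\Sigma$ we have
$$\left(\Delta_\Sigma+|A_\Sigma|^2\right)\left(1+|x|^2\right)\ge4.$$
Push $\Sigma\cap B_{2k}$ into $\Omega$ by the normal distance $\epsilon(1+|x|^2)$. For small $\epsilon=\epsilon(k)$, the mean curvature vector of the new surface is non-zero and points away from $\Sigma$. Intersect the region beyond this surface with a ball of radius close to $k$ whose boundary is transversal to it. The edges of the intersection are convex, so they can be rounded off preserving strict mean convexity. Let $\Omega_k$ be the component containing $x_0$.

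By Theorem \ref{dirichlet}, there is $U_k$ with $QU_k=c$ in $\Omega_k$ and $U_k=V$ on $\partial\Omega_k$. The comparison principle gives $U_k\le V$. Thus
$$U_k(y)-U_k(x_0)\ge V(y)-V(x_0)\quad\text{for }y\in\partial\Omega_k.$$
A bounded sequence $y_k\in\partial\Omega_k$ accumulates only on $\Sigma$, so $V(y_k)\to\infty$. Hence the distance from $(x_0,U_k(x_0))$ to the boundary of the graph of $U_k$ tends to infinity, and Lemma \ref{no loss} applies.
\end{proof}

\begin{lemma}\label{super}
Let $\kappa(\Sigma)=1$, $d=\dist(\cdot,\Sigma)$ and $\epsilon>0$. There is $V\in C^\infty(\Omega)$ with
$$QV\le3+2\epsilon\quad\text{and}\quad V\ge-\frac{\log\min\{d,1\}}{2+2\epsilon}-C.$$
\end{lemma}
\begin{proof}
By Theorem \ref{min facts}(2), $d$ is smooth on $\{0<d<1\}$. If $\pm k$ are the principal curvatures at the nearest point of $\Sigma$, then
$$-\Delta_{\R^3}d=\frac{2k^2d}{1-k^2d^2}\le\frac{2d}{1-d^2}=\tan(2\arctan d).$$
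Choose a smooth $m:[0,\frac\pi2]\to[0,\frac\pi2]$ with $m(0)=0$, $m(s)\ge s$, $0\le m'\le1+\epsilon$, and $m=\frac\pi2$ near $\frac\pi2$. Set $\beta(d)=m(2\arctan d)$ and $V=\psi(d)$, where $\psi'=-\cot\beta$. The function $\psi$ is constant near $1$, and we extend it by this constant. For $d<1$,
$$QV=\frac{\psi''}{1+\psi'^2}+\psi'\Delta_{\R^3}d\le\beta'+\cot\beta\,\tan(2\arctan d)\le2(1+\epsilon)+1.$$
Elsewhere $QV=0$. The lower bound for $V$ follows from $\beta\le(2+2\epsilon)d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{domain thm}]
Lemmas \ref{boundary} and \ref{sign} give the necessity of the condition, the boundary behaviour and both lower bounds on the speed.

Conversely, let $\Omega$ be a side of $\Sigma$. By scaling, we may assume $\kappa(\Sigma)=1$. By Lemmas \ref{super gives sol} and \ref{super}, every speed $c>3$ occurs. If $U$ is complete with speed $c>0$, Lemma \ref{sign} allows us to take $V=U$ in Lemma \ref{super gives sol}, so every larger speed occurs. The infimum $c_*$ of these speeds is positive, and it is attained by Lemma \ref{no loss}.
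\end{proof}

\section{Existence of a Solution and Local Convergence}\label{exist sec}

From now on $n$ is arbitrary, and $U:\Omega\to\R$ is a translating graph with speed $c\ge0$. For a given $u$, we write
$$v=u-ct,\qquad f=v-U,\qquad \tilde W=\sqrt{1+|Dv|^2},\qquad Z=\frac{Dv}{\tilde W}-\frac{DU}W.$$
Let $G\Subset\Omega$ be a smooth domain with outer normal $\gamma$, and let $f_0\in C_c^\infty(G)$. Theorem \ref{angle} gives a smooth function $u$ on $\ol G\times[0,\infty)$ that fulfills \eqref{mcf} and
\begin{equation}\label{approx}
u(\cdot,0)=U+f_0,\qquad Z\cdot\gamma=0\quad\text{on }\partial G.
\end{equation}
This problem is invariant under adding constants, and $U+ct$ solves it for $f_0=0$. By the comparison principle, the supremum distance between two of its solutions does not increase. In particular, $|f|\le\sup|f_0|$.

Let $\nu$ and $\tilde\nu$ be the upward unit normals to the graphs of $U$ and $v$, as functions of $x$. Define
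$$\omega=\tfrac12\tilde W|\tilde\nu-\nu|^2=\tilde W-\frac{1+Dv\cdot DU}{W}.$$
Let $\phi$ solve $\phi'+c\phi=1$, $\phi(0)=0$, and set $\Phi(s)=\int_0^s\phi(\tau)e^{c\tau}d\tau$. Then $\phi'>0$, and $\Phi(s)>0$ for $s\ne0$.

\begin{lemma}\label{energy}
For the solution of \eqref{approx} and all $t\ge0$,
$$\int_G\Phi(f)\,d\mu+\frac t2\int_Ge^{cv}\omega\,dx\le C,$$
where $C$ depends on $U$ and $f_0$, but not on $G$ or $t$.
\end{lemma}
\begin{proof}
We have $\divergence Z=(\dot v+c)/\tilde W-c/W$. Direct calculation gives
\begin{equation}\label{identities}
\divergence\left(e^{cv}Z\right)=e^{cv}\left(\frac{\dot v}{\tilde W}+c\,\omega\right),\qquad
Z\cdot Df=(\tilde W+W)(1-\tilde\nu\cdot\nu)\ge\omega.
\end{equation}
Set
$$E=\int_Ge^{cv}\omega\,dx,\qquad I=\int_Ge^{cv}\frac{\dot v^2}{\tilde W}\,dx,\qquad J=\int_G\Phi(f)\,d\mu.$$
By \eqref{approx}, no boundary terms arise when we integrate by parts. So
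$$\dot E=\int_Ge^{cv}\left(c\,\omega\,\dot v+Z\cdot D\dot v\right)dx=-I.$$
Multiplying the first identity in \eqref{identities} by $\phi(f)$ yields
$$\int_G\phi(f)e^{cv}\frac{\dot v}{\tilde W}\,dx=-\int_Ge^{cv}\left(\phi'(f)\,Z\cdot Df+c\,\phi(f)\,\omega\right)dx\le-E.$$
Let $b$ be the maximum of $|\phi(s)|$ for $|s|\le\sup|f_0|$. Since $|W^{-1}-\tilde W^{-1}|\le|\tilde\nu-\nu|$, the Cauchy--Schwarz inequality gives
$$\dot J=\int_G\phi(f)e^{cv}\frac{\dot v}W\,dx\le-E+b\sqrt{2EI}\le-\tfrac12E+b^2I.$$
Thus $\frac d{dt}(J+b^2E)\le-\frac12E$. As $E$ is non-increasing,
$$J(t)+\tfrac t2E(t)\le J(0)+b^2E(0).$$
The integrands on the right are supported in the support of $f_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab thm}(i)]
Choose $f_0^j\in C_c^\infty(\Omega)$ converging uniformly to $u_0-U$. Let $G_k\Subset\Omega$ be smooth domains exhausting $\Omega$ such that $G_k$ contains the supports of $f_0^1,\dots,f_0^k$. For $j\le k$, let $f^{k,j}$ be given by \eqref{approx} on $G_k$ with data $f_0^j$.

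These functions are uniformly bounded. We apply Theorem \ref{interior} on time intervals of length at most one. It bounds all their derivatives on $K\times[\epsilon,\infty)$, for $K\subset\Omega$ compact, $\epsilon>0$ and $k$ large. Along a diagonal subsequence $k\to\infty$, we obtain limits $f^{k,j}\to f^j$ and $f^{k,k}\to f$ with
\begin{equation}\label{contract}
|f-f^j|\le\sup|u_0-U-f_0^j|.
\end{equation}
The initial data are locally equicontinuous. Comparison with small shrinking spheres therefore shows that they are attained locally uniformly, independently of $k$. So $u=U+ct+f$ is a solution with initial data $u_0$. Up to here we have not used the mass.

Fix $j$. Each sequence of times tending to infinity has a subsequence along which $f^j(\cdot,t)$ converges locally smoothly. By Lemma \ref{energy}, the limit has $\omega=0$, so it is a constant $a$. The same lemma gives $\Phi(a)\mu(K)\le C$ for all compact $K\subset\Omega$. As the mass is infinite, $a=0$. Hence $f^j(\cdot,t)\to0$ locally uniformly. By \eqref{contract}, the same holds for $f$, and the derivative bounds make the convergence smooth.
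\end{proof}

\section{Uniform Convergence to a Translating Solution}\label{conv sec}

In this section, $U$ is complete and $|A|$ is bounded. We identify $\Omega$ with $M$, and constants may depend on $U$. By the remarks after \eqref{jacobi}, $M$ has bounded geometry and the operator
$$Lh=\Delta h+\langle c\nabla U-2\nabla\log W,\nabla h\rangle$$
has coefficients that are bounded together with all their derivatives. It is symmetric with respect to $d\mu=e^{cU}W^{-2}d\mathrm{vol}_M$. Smoothing the distance function of $M$, we find for each $y\in M$ a function $\rho_y$ with
$$\dist(y,\cdot)\le\rho_y\le\dist(y,\cdot)+1,\qquad|\nabla^j\rho_y|\le C(j)\quad\text{for }j\ge1.$$

The next estimate is uniform, although $W$ is in general unbounded.

\begin{lemma}\label{expansion}
There is $C_1$ such that, for smooth $f$ and wherever $|\nabla f|\le\frac12$,
$$|Q(U+f)-c-Lf|\le C_1|\nabla f|\left(|\nabla f|+|\nabla^2f|\right).$$
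\end{lemma}
\begin{proof}
Let $g$ and $\tilde g$ be the metrics of the graphs of $U$ and $U+f$, and let $s=\langle\nabla U,\nabla f\rangle$. The Christoffel symbols of $g$ are $U_{ij}\nabla^kU$, where $U_{ij}$ is the Euclidean Hessian. Hence
$$Q(U+f)=\tilde g^{ij}\left(\nabla_i\nabla_jf+(1+s)U_{ij}\right).$$
We invert $\tilde g=g+dU\otimes df+df\otimes dU+df\otimes df$, using $|\nabla U|^2=1-W^{-2}$:
$$\tilde g^{-1}=g^{-1}+\frac{|\nabla f|^2\nabla U\otimes\nabla U-(1+s)(\nabla U\otimes\nabla f+\nabla f\otimes\nabla U)-W^{-2}\nabla f\otimes\nabla f}{N},$$
where $N=(1+s)^2+W^{-2}|\nabla f|^2\ge\frac14$. Now $g^{ij}U_{ij}=c$, $U_{ij}\nabla^jU=\nabla_i\log W$ and $U_{ij}=WA_{ij}$. Therefore
$$\tilde g^{ij}U_{ij}=c+\frac{|\nabla f|^2\langle\nabla U,\nabla\log W\rangle-2(1+s)\langle\nabla f,\nabla\log W\rangle-W^{-1}A(\nabla f,\nabla f)}N.$$
This equals $c-2\langle\nabla f,\nabla\log W\rangle+O(|\nabla f|^2)$. Together with $\tilde g^{-1}=g^{-1}+O(|\nabla f|)$, it proves the claim.
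\end{proof}

We call a smooth function $b$ on $M\times[t_0,\infty)$ a \emph{barrier} if it is bounded from below, $|\nabla b|\le\frac14$, $|\nabla^2b|\le1$, and
\begin{equation}\label{barrier}
\dot b\ge Lb+C_1|\nabla b|\left(|\nabla b|+|\nabla^2b|\right).
\end{equation}

\begin{lemma}\label{comparison}
Let $w=\pm(u-U-ct)$ for a solution $u$, or let $w$ be a bounded solution of $\dot w=Lw$. If $b$ is a barrier and $w\le b$ at time $t_0$, then $w\le b$ for $t\ge t_0$. Moreover, $\sup w(\cdot,t)$ is non-increasing, and if $w(\cdot,0)$ vanishes at infinity, so does $w(\cdot,t)$ for each $t$.
\end{lemma}
\begin{proof}
For a large constant $C$ and all small $\epsilon>0$, the function $b_\epsilon=b+\epsilon(1+\rho_y+Ct)$ has $|\nabla b_\epsilon|\le\frac12$ and satisfies \eqref{barrier} strictly. By Lemma \ref{expansion}, $U+ct+b_\epsilon$ is a strict supersolution of \eqref{mcf} and $U+ct-b_\epsilon$ is a strict subsolution. Also $\dot b_\epsilon>Lb_\epsilon$.

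Since $\rho_y$ is proper, $w<b_\epsilon$ outside a compact set on each bounded time interval. The strict inequalities exclude a first point of contact. We let $\epsilon\to0$ to obtain the first claim.

Constants are barriers, which gives the second. For the third, note that $\epsilon(1+\rho_y+Ct)$ is a barrier for small $\epsilon$. It lies above $|w(\cdot,0)|$ if $y$ is outside a large compact set. For such $y$, we get $|w(y,t)|\le\epsilon(2+Ct)$.
\end{proof}

Fix $y_0\in M$ and a smooth $\zeta:\R\to[0,1]$ with $\zeta=1$ on $(-\infty,0]$ and $\zeta=0$ on $[1,\infty)$. For $R\ge1$, let
$$h_0=\zeta(\rho_{y_0}-R),\qquad h(\cdot,t)=e^{tL}h_0.$$
Then $0\le h\le1$. By local parabolic estimates, $\nabla h$, $\nabla^2h$ and $\nabla^3h$ are bounded on $M\times[0,\infty)$, independently of $R$.

\begin{lemma}\label{linear}
If the mass is infinite, $h(\cdot,t)\to0$ uniformly as $t\to\infty$. If it is finite, $h(\cdot,t)$ converges locally uniformly to a positive constant.
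\end{lemma}
\begin{proof}
As $M$ is complete, the kernel of $L$ in $L^2(\mu)$ consists of the square integrable constants. By the spectral theorem, $h(\cdot,t)$ converges in $L^2(\mu)$ to the projection of $h_0$ onto this kernel. By the gradient bound, it also converges locally uniformly. This settles the case of finite mass. For infinite mass the limit is zero, and it remains to prove uniformity.

We claim that, for each $\tau>0$,
\begin{equation}\label{slow}
\sup|h(\cdot,t+\tau)-h(\cdot,t)|\to0\quad\text{as }t\to\infty.
\end{equation}
Let $w(\cdot,t)=\pm(h(\cdot,t+\tau)-h(\cdot,t))$. Then $m(t)=\sup w(\cdot,t)$ decreases to a limit $m$. Fix an integer $k\ge1$. From time $t-(k+1)\tau$ on, the function $m(t-(k+1)\tau)-w$ is a non-negative solution of the linear equation. Its infimum at time $t$ tends to zero as $t\to\infty$. The parabolic Harnack inequality holds uniformly on $M$, so there are points $x_t$ with
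$$w(x_t,t-j\tau)\to m\quad\text{for }j=1,\dots,k.$$
The sum of these $k$ values telescopes and is at most $1$. Hence $km\le1$ for all $k$, and \eqref{slow} follows.

Fix $k$ again. Each $h(\cdot,t)$ vanishes at infinity, and $h(\cdot,t)\to0$ locally uniformly. So we can choose times $\tau_1<\dots<\tau_k$ such that the sets $\{h(\cdot,\tau_j)>1/k\}$ are pairwise disjoint. Then
$$\frac1k\sum_{j=1}^kh(\cdot,\tau_j+t)\le\frac2k$$
holds for $t=0$, and by Lemma \ref{comparison} for all $t\ge0$. With \eqref{slow}, we obtain $\limsup_{t\to\infty}\sup h(\cdot,t)\le2/k$.
\end{proof}

We now compare the nonlinear and the linear flow. The error does not grow with time.

\begin{lemma}\label{quadratic}
There are $\delta_0,C_2>0$, independent of $R$, with the following property. Let $w=\pm(u-U-ct)$ for a solution $u$, let $a\in\R$ and $|\delta|\le\delta_0$. If $w(\cdot,t_0)\le a+\delta h_0$, then
$$w(\cdot,t_0+t)\le a+\delta h(\cdot,t)+C_2\delta^2\quad\text{for all }t\ge0.$$
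\end{lemma}
\begin{proof}
Let $\Lambda$ bound the tensor $\Ric-\nabla^2(cU-2\log W)$. By Bochner's formula,
$$(\partial_t-L)h^2=-2|\nabla h|^2,\qquad(\partial_t-L)|\nabla h|^2\le-2|\nabla^2h|^2+2\Lambda|\nabla h|^2.$$
Set $q=3C_1\left((1+\Lambda)h^2+|\nabla h|^2\right)$, and let $C_2$ be an upper bound for $q$ that is independent of $R$. The function
$$b=a+\delta h+\delta^2(C_2-q)$$
satisfies
$$\dot b-Lb\ge6C_1\delta^2\left(|\nabla h|^2+|\nabla^2h|^2\right).$$
The bounds on $h$ give $|\nabla q|\le C|\nabla h|$ and $|\nabla^2q|\le C(|\nabla h|+|\nabla^2h|)$, because $\nabla^3h$ occurs only multiplied by $\nabla h$. For small $\delta_0$, it follows that
$$|\nabla b|\left(|\nabla b|+|\nabla^2b|\right)\le4\delta^2|\nabla h|\left(|\nabla h|+|\nabla^2h|\right)\le6\delta^2\left(|\nabla h|^2+|\nabla^2h|^2\right),$$
and that $|\nabla b|\le\frac14$, $|\nabla^2b|\le1$. So $b$ is a barrier. We shift it in time by $t_0$ and apply Lemma \ref{comparison}.
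\end{proof}

\begin{proof}[Proof of Theorem \ref{stab thm}(ii) and (iii)]
Assume that the mass is infinite, and let $w=\pm(u-U-ct)$. Suppose that $\sup w(\cdot,t)$ decreases to some $m>0$. Fix
$$0<\delta<\min\{\delta_0,\,m,\,1/(2C_2)\}$$
and a time $t_0$ with $w(\cdot,t_0)\le m+\delta/2$. By Lemma \ref{comparison}, the set $\{w(\cdot,t_0)\ge m-\delta/2\}$ is compact. Choose $R$ such that $h_0=1$ on it. Then $w(\cdot,t_0)\le m-\delta/2+\delta h_0$. Lemmas \ref{linear} and \ref{quadratic} imply
$$m\le m-\delta/2+C_2\delta^2<m.$$
This contradiction proves (ii).

If the mass is finite, fix $R=1$ and take $u_0=U+\delta h_0$ with $\delta>0$. Lemma \ref{quadratic}, applied to $-(u-U-ct)$ and $-\delta$, gives $u-U-ct\ge\delta h-C_2\delta^2$. By Lemma \ref{linear}, the right-hand side has a positive limit if $\delta$ is small.
\end{proof}

\section{Translating Solutions of Infinite Mass}\label{mass sec}

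\begin{lemma}\label{sinks}
Let $U$ have speed $c>0$ and finite mass. If $|x_k|\to\infty$ and $B_{2r}(x_k)\subset\Omega$ for a fixed $r>0$, then $U(x_k)\to-\infty$.
\end{lemma}
\begin{proof}
Suppose not. After passing to a subsequence and adding a constant to $U$, we have $U(x_k)\ge r$, and the balls are disjoint.

The unit vector field $\nu(x)$ on $\Omega\times\R$ has $|\divergence\nu|\le c$. By the divergence theorem, a compactly supported modification of the subgraph of $U$ lowers its perimeter by at most $c$ times the modified volume. The density estimate for such sets \cite[Theorem 21.11]{Maggi} shows that the subgraph fills a fixed fraction of the ball of radius $r$ about $(x_k,U(x_k))$. So the sets $S_k=B_r(x_k)\cap\{U>0\}$ have measure at least some $\theta>0$.

Let $\eta$ be a cutoff function for $B_r(x_k)$ in $B_{2r}(x_k)$. Testing $\divergence(DU/W)=c/W$ with $\eta e^{-cU_+}$, where $U_+=\max\{U,0\}$, gives
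$$c\int_{\{U>0\}}\eta\,e^{-cU}\frac{|DU|^2}W\,dx\le\int(c\,\eta+|D\eta|)\,dx\le C.$$
Hence $\int_{S_k}e^{-cU}W\,dx\le C$. By the Cauchy--Schwarz inequality, $\theta^2\le C\mu(S_k)$ for all $k$, which is impossible for finite mass.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mass thm}]
In each case we assume that the mass is finite.

(a) By Lemma \ref{sinks}, $U$ attains a maximum. There $QU\le0<c$, a contradiction.

(b) The domain of a complete convex translating graph is $\R^n$ or a slab \cite{Wang,BLL}. As $n\ge2$, it contains a tube about a line. The convex function $U$ is bounded from below on one half of this line, contrary to Lemma \ref{sinks}.

(c) Scale so that $\kappa(\Sigma)=1$. By Lemma \ref{curv}, $M$ has bounded geometry and $\log(e^{cU}W^{-2})$ has bounded gradient. So the integrable function $e^{cU}W^{-2}$ on $M$ vanishes at infinity. For $w=e^{-cU/2}$, this means that
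\begin{equation}\label{large}
w^2+4c^{-2}|Dw|^2=e^{-cU}W^2\to\infty
\end{equation}
as we leave the compact subsets of $\Omega$.

Given $x\in\Omega$, let $r=\frac12\min\{d(x),1\}$. The function $y\mapsto w(y)+w(x)|y-x|^2/r^2$ attains its minimum over $\ol B_r(x)$ at an interior point $y$. There $w(y)\le w(x)$ and $|Dw(y)|\le2w(x)/r$. If $x$ leaves the compact subsets of $\Omega$, so does $y$. Then \eqref{large} gives $w(x)/r\to\infty$, that is,
$$U(x)+\frac2c\log\min\{d(x),1\}\to-\infty.$$
Take $V$ from Lemma \ref{super} with $4+4\epsilon\le c$. Then $U-V$ attains a maximum in $\Omega$. There $c=QU\le QV\le3+2\epsilon$, a contradiction.
\end{proof}

\begin{appendix}

\section{Minimal Surfaces}\label{min app}

The following is proved in \cite{FS} for $n=2$, and in \cite{CL}, \cite{CLMS} and \cite{Maz} for $n=3$, $4$ and $5$. Our three main theorems use only $n=2$ and $n=3$.

\begin{theorem}\label{bernstein}
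For $2\le n\le5$, every complete, two-sided, stable minimal immersion of an $n$-manifold into $\R^{n+1}$ is flat.
\end{theorem}

We also use results of Rosenberg \cite{Ros}, Meeks and Rosenberg \cite{MR}, and Hoffman and Meeks \cite{HM}, in this order.

\begin{theorem}\label{min facts}
For connected minimal surfaces in $\R^3$, the following hold.
\begin{enumerate}
\item A complete, injectively immersed one of bounded curvature is properly embedded.
\item If $\Sigma$ is properly embedded and non-flat and $\kappa(\Sigma)\le1$, its normal exponential map is an embedding on the vectors of length less than $1$.
\item Two disjoint, properly immersed ones are parallel planes.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{frankel}
Let $\Sigma$ be a connected, non-flat, properly embedded minimal surface and $\Omega$ a component of $\R^3\setminus\Sigma$. Then $\Sigma$ is the only connected, properly embedded minimal surface in $\ol\Omega$.
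\end{corollary}
\begin{proof}
Any such surface meets $\Sigma$ by (3). It lies on one side of $\Sigma$, so the strong maximum principle shows that the two coincide.
\end{proof}

\section{Boundary Value Problems and Interior Estimates}\label{pde app}

The first result is part of Serrin's theory \cite{Ser}, see also \cite[Chapters 13--15]{GT}. The required height bounds come from constants and from the rotationally symmetric entire translator.

\begin{theorem}\label{dirichlet}
Let $G\subset\R^n$, $n\ge2$, be a bounded, smooth, strictly mean convex domain, and let $c>0$. For all smooth boundary values, the Dirichlet problem for $QU=c$ has a solution in $C^\infty(\ol G)$.
\end{theorem}

Long time existence with prescribed contact angle is due to Guan \cite{Guan}.

\begin{theorem}\label{angle}
Let $G\subset\R^n$ be a bounded smooth domain with outer normal $\gamma$, and let $\alpha\in C^\infty(\partial G)$, $|\alpha|<1$. For smooth compatible initial data, \eqref{mcf} has a smooth solution on $\ol G\times[0,\infty)$ with $Du\cdot\gamma=\alpha\sqrt{1+|Du|^2}$ on $\partial G$.
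\end{theorem}

In \eqref{approx}, the data are compatible to all orders, since they agree with $U$ near $\partial G$. For the next result, see \cite{EH,CM}.

\begin{theorem}\label{interior}
Let $u$ solve \eqref{mcf} smoothly on $B_r(0)\times[0,t]$ with oscillation at most $m$. Then each derivative of $u$ at $(0,t)$ is bounded in terms of its order, $n$, $r$, $t$ and $m$.
\end{theorem}

\section{Stability of Entire Minimal Graphs}\label{graph app}

Theorem \ref{stab thm} includes the speed $c=0$.

\begin{corollary}
The conclusion of Theorem \ref{stab thm}(i) holds for every entire minimal graph $U:\R^n\to\R$ with $|U(x)|=o(|x|^{n+1})$.
\end{corollary}
\begin{proof}
Testing the minimal surface equation with $U$ times a cutoff function gives
$$\int_{B_R}W\,dx\le CR^{n-1}\Big(R+\sup_{B_{2R}}|U|\Big)=o(R^{2n}).$$
Since $|B_R|^2\le\mu(B_R)\int_{B_R}W\,dx$, the mass is infinite.
\end{proof}

This applies to the non-flat minimal graph over $\R^8$ of Bombieri, De Giorgi and Giusti \cite{BDG}, which has cubic growth \cite{PKW}.

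\end{appendix}

\end{document}
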